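\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}
\newtheorem*{assumptionT}{Assumption (T)}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\fra}{\mathfrak a}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
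\newcommand{\dbar}{\,\bar{\mathrm d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title[Weyl asymptotics for the Dirichlet--to--Neumann operator]{Weyl asymptotics for the Dirichlet--to--Neumann operator of elliptic systems on Lipschitz and convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $N_0$ be the Dirichlet--to--Neumann operator of a Hermitian elliptic system, for instance the Lam\'e system, on a bounded Lipschitz domain in $\R^{n+1}$. We prove Weyl's law for $N_0$ with remainder $O(\lambda^n\omega(1/\lambda))$, where $\omega$ combines the modulus of continuity of the coefficients with the $L^1$-modulus of continuity of the normal. For Lipschitz coefficients this gives the optimal remainder $O(\lambda^{n-1})$ on every convex domain, and more generally whenever the normal has bounded variation. On the same domains, for constant coefficients, we obtain two-term asymptotics for the trace of $\mathrm e^{-tN_0}$ and for Riesz means of every positive order. For the Laplacian, the second coefficient is a multiple of the mean curvature measure plus an integral over the edges.
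\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subseteq\R^{n+1}$, $n\ge1$, be a bounded Lipschitz domain with boundary $\Gamma$ and surface measure $\sigma$. Let $A$ be a continuous Hermitian coefficient matrix on $\overline\Omega$ for a system of size $m\geq 1$, and put
\[
\fra[u]=\int_\Omega A\nabla u\cdot\overline{\nabla u}\qquad(u\in W^{1,2}(\Omega;\C^m)).
\]
We require ellipticity in the form
\begin{equation}\label{K}
\fra[u]\ge0\qquad\text{and}\qquad\|\nabla u\|_2^2\lesssim\fra[u]+\|u\|_{L^2(\Gamma)}^2 .
\end{equation}
This holds if $A$ is positive definite. By Korn's inequality it also holds for linear elasticity. The Dirichlet--to--Neumann operator $N_0$ maps the trace of a solution of $\operatorname{div}A\nabla u=0$ to its conormal derivative. It is self-adjoint in $L^2(\Gamma)$, with eigenvalues $0\le\lambda_1\le\lambda_2\le\dots$, and we write $\cN(\lambda)=\#\{j:\lambda_j<\lambda\}$.

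Bechtel and Ouhabaz \cite{BO} investigated how much of the smooth theory of the semigroup $\mathrm e^{-tN_0}$ survives for systems on Lipschitz domains. There the pseudodifferential calculus and the Poisson bounds of \cite{tEO} are not available, and they used commutators with Lipschitz functions instead. Their results and open problems concern $L^p$-estimates, which we do not treat. We ask the same question for the trace of the semigroup and for the distribution of the eigenvalues.

For smooth data one has $\cN(\lambda)=W_0\lambda^n+O(\lambda^{n-1})$, see \cite{Ho,Iv1}. The constant $W_0$ is defined in \eqref{W0}; for the Laplacian it is $(2\pi)^{-n}|\mathbb B^n|\sigma(\Gamma)$. For the Laplacian, moreover, the second coefficient of the heat trace is a multiple of the total mean curvature \cite{PS}.

Much less is known on rough domains. The leading term was obtained by Sandgren \cite{Sa} for $C^2$-domains and by Agranovich \cite{Ag} for Lipschitz domains that are $C^1$ off a closed null set. General Lipschitz domains were reached by Karpukhin, Lagac\'e and Polterovich \cite{KLP} in the plane and by Rozenblum \cite{Ro} in all dimensions. These results concern scalar equations and give no rate. For the Lam\'e system see \cite{AAL}; we know of no Weyl law for such a system on a general Lipschitz domain. Girouard, Karpukhin, Levitin and Polterovich \cite{GKLP} proved the remainder $O(\lambda^{n-1})$ for the Laplacian on $C^{2,\alpha}$-domains, and on $C^{1,1}$-domains if $n=1$. Finer asymptotics are available for curvilinear polygons \cite{LPPS}, for cuboids \cite{GLPS} and for certain piecewise smooth domains \cite{Iv2}.

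To state our results, fix finitely many compactly supported Lipschitz functions $\varphi_j:\R^n\to\R$ such that near each boundary point $\Omega$ is, up to a rigid motion, the region above the graph of some $\varphi_j$. Put
\[
\omega(s)=s+\sup_{|X-Y|\le s}|A(X)-A(Y)|+\max_j\sup_{|y|\le s}\|\nabla\varphi_j(\cdot+y)-\nabla\varphi_j\|_{L^1(\R^n)} .
\]
On every Lipschitz domain, $\omega(s)\to0$ as $s\to0$.

\begin{theorem*}[Weyl's law with a rate -- Lipschitz domain]
For all $\lambda\ge1$,
\begin{equation}\label{main1}
|\cN(\lambda)-W_0\lambda^n|\lesssim\lambda^n\,\omega(1/\lambda).
\end{equation}
\end{theorem*}

We say that $\Gamma$ has \emph{finite total curvature} if the $\varphi_j$ can be chosen with $\nabla\varphi_j\in BV(\R^n)$. Every bounded convex domain has this property, because the Hessian of a convex function is a measure. So do $C^{1,1}$-domains and Lipschitz polyhedra. The singular points of such a boundary may be dense.

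\begin{theorem*}[Sharp remainder -- convex domain]
Suppose that $\Omega$ is convex, or just that $\Gamma$ has finite total curvature, and that $A$ is Lipschitz. Then $\cN(\lambda)=W_0\lambda^n+O(\lambda^{n-1})$.
\end{theorem*}

For the Laplacian on a ball, $\cN$ has jumps of order $\lambda^{n-1}$. Hence this remainder is optimal, and in general a second term can exist only after averaging. We show that an arbitrarily small amount of averaging suffices.

Let $J\subseteq\Gamma$ be the set of edge points, at which $\Omega$ blows up to a wedge of interior angle $\vartheta\ne\pi$. Let $\mathsf H$ be the mean curvature measure on $\Gamma\setminus J$, including its singular part; see \eqref{H}.

\begin{theorem*}[Two-term asymptotics -- convex domain]
Suppose that $\Omega$ is convex, or just that $\Gamma$ has finite total curvature, and that $A$ is constant. There is $W_1\in\R$ such that, for every $\gamma>0$,
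\begin{align}
\sum_j(\lambda-\lambda_j)_+^\gamma&=\tbinom{n+\gamma}{n}^{-1}W_0\lambda^{n+\gamma}+\tbinom{n-1+\gamma}{n-1}^{-1}W_1\lambda^{n-1+\gamma}+o(\lambda^{n-1+\gamma}),\label{riesz}\\
\tr\mathrm e^{-tN_0}&=n!\,W_0\,t^{-n}+(n-1)!\,W_1\,t^{1-n}+o(t^{1-n})\label{heat}
\end{align}
as $\lambda\to\infty$ and $t\to0$. For the Laplacian,
\begin{equation}\label{W1}
W_1=\frac{(n-1)|\mathbb B^n|}{2(2\pi)^n}\,\mathsf H(\Gamma\setminus J)+\int_Jb_n(\vartheta)\dd\cH^{n-1},
\end{equation}
where the function $b_n$ depends only on $n$.
\end{theorem*}

For example, the spectrum of a convex $C^1$-domain in $\R^3$ determines its mean width, which equals $2W_1$. The function $b_n$ is given by an integral over a wedge, and we do not compute it in closed form. Frank and Larson \cite{FL} proved the analogue of \eqref{riesz} for the Dirichlet and Neumann Laplacians. Like them, we combine an order-sharp bound with asymptotics for smooth averages.

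The main step is Theorem~\ref{T:matrix}, which counts the negative eigenvalues of a matrix that is locally almost Toeplitz. Its error is the total variation of the symbol, and no logarithm is lost. We add a small absorbing potential, which turns the count into the argument of a determinant, in the spirit of Pleijel \cite{Pl}. We then show that this argument obeys an inclusion--exclusion rule in frequency space. For this we use a rotation of two copies of the operator, a device from relative index theory (compare \cite{GL}). On each small piece of frequency space all waves travel in one direction. There, a commutator with a Lipschitz function is positive, as in Mourre's theory \cite{Mo}, and the determinant can be computed by an approximate Combes--Thomas conjugation \cite{CT}. This is done in Section~\ref{S:matrix}.

In Section~\ref{S:Lip} we reduce $N_0-\lambda$ to such a matrix. We use local averages and energy-minimizing trial functions, as in numerical homogenization \cite{MP}. In Section~\ref{S:second} the second term is obtained from the Birman--Solomyak trace formula \cite{BS} and the fine structure of $BV$-functions.

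Two natural questions remain.

\begin{problem}
On a general convex domain, does $\cN$ itself have two-term asymptotics under a non-periodicity condition on the geodesics of $\Gamma$?
\end{problem}

\begin{problem}
What remains of these results if $A$ is not Hermitian, or only measurable?
\end{problem}

\subsection*{Notation}
Forms are linear in the first argument, and $Q[u]=Q(u,u)$. We write $n_-(Q)$ for the largest dimension of a subspace on which $Q$ is negative definite, and $\Re T=\frac12(T+T^*)$. Further, $\la x\ra=(1+|x|^2)^{1/2}$, $\HH=\R^n\times(0,\infty)$, $\T^n=\R^n/2\pi\Z^n$ and $\dbar\xi=(2\pi)^{-n}\dd\xi$. The norm of $L^2(\Gamma)$ is $\|\cdot\|_\Gamma$. A function also denotes its multiplication operator, and $\chi(D)$ is a Fourier multiplier. We omit the target space $\C^m$.

\section{Preliminaries}

\subsection{The counting function}
By \eqref{K}, $W^{1,2}(\Omega)$ is the direct sum of the space of solutions and $W_0^{1,2}(\Omega)$. The operator $N_0$ is associated with the restriction of $\fra$ to the solutions, which are identified with their traces; compare \cite[Sec.~2]{BO}. The two summands are orthogonal for $\fra-\lambda\|\cdot\|_\Gamma^2$, and this form is nonnegative on the second one. Therefore
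\begin{equation}\label{count}
\cN(\lambda)=n_-\bigl(\fra-\lambda\|\cdot\|_\Gamma^2\bigr)\quad\text{on }W^{1,2}(\Omega).
\end{equation}
We often pass to the dilated domain $\delta^{-1}\Omega$ with coefficients $A(\delta\,\cdot)$, where $\delta$ is small. Its Dirichlet--to--Neumann operator is unitarily equivalent to $\delta N_0$, and \eqref{K} becomes
\begin{equation}\label{Kdelta}
\|\nabla u\|_2^2\lesssim\fra[u]+\delta\|u\|_\Gamma^2 .
\end{equation}

\subsection{Charts}\label{S:charts}
In a chart we flatten the boundary by $\Psi(x,t)=(x,\varphi(x)+t)$. This turns $A$ into a matrix $\tilde A(x,t)$ and $\sigma$ into $\rho\dd x$, where $\rho=\la\nabla\varphi\ra$. The pair $\alpha(x,t)=(\tilde A(x,t),\rho(x))$ is a smooth function of $A(\Psi(x,t))$ and $\nabla\varphi(x)$.

Let $\cA$ be the compact convex set of constant pairs $\alpha=(A,\rho)$ with $A$ Hermitian, $|A|\le C$, $1\le\rho\le C$, and
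\begin{equation}\label{half}
\int_\HH A\nabla u\cdot\overline{\nabla u}\ge c\|\nabla u\|_2^2\qquad(u\in C_c^\infty(\overline\HH)).
\end{equation}
For suitable $c$ and $C$ we have $\alpha(x,0)\in\cA$ at every Lebesgue point $x$ of $\nabla\varphi$. To see this, dilate about $x$, apply \eqref{Kdelta} to a fixed $u$ and let $\delta\to0$.

We shall use Hardy's inequality
\begin{equation}\label{hardy}
\int_0^T\frac{|u|^2}{(1+t)^2}\dd t\le2|u(0)|^2+4\int_0^T|u'|^2\dd t .
\end{equation}

\subsection{The principal symbol}
Let $(A,\rho)\in\cA$ and $0\neq(\xi,s)\in\R^n\times\R$. Testing \eqref{half} with plane waves shows that
\[
\fra_{\xi,s}[u]=\int_0^\infty A(i\xi u,u')\cdot\overline{(i\xi u,u')}+s^2|u|^2\dd t
\]
is coercive on $W^{1,2}(0,\infty)$. By uniqueness and translation invariance, its minimizer with $u(0)=c$ has the form $\mathrm e^{-tM}c$, where the spectrum of the matrix $M$ lies in the open right half-plane. There is a positive definite matrix $p$ with
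\begin{equation}\label{ode}
\fra_{\xi,s}(\mathrm e^{-tM}c,u)=pc\cdot\overline{u(0)}\qquad(u\in W^{1,2}(0,\infty)).
\end{equation}
By the Lax--Milgram lemma and scaling, $M=M_A(\xi,s)$ and $p=p_A(\xi,s)$ are smooth in all variables and positively homogeneous of degree one in $(\xi,s)$. In particular,
\[
W(\alpha)=\int_{\R^n}n_-\bigl(p_A(\xi,0)-\rho\bigr)\dbar\xi=\frac{\rho^n}{n(2\pi)^n}\int_{|\xi|=1}\tr p_A(\xi,0)^{-n}
\]
is a smooth function of $\alpha$.

For almost every $X\in\Gamma$ let $p(X,\xi)=p_{A(X)}(\xi,0)$, computed in orthonormal coordinates in which the tangent half-space is $\HH$. We define
\begin{equation}\label{W0}
W_0=\int_\Gamma\int_{T_X\Gamma}n_-\bigl(p(X,\xi)-1\bigr)\dbar\xi\dd\sigma(X).
\end{equation}
The shear that flattens the tangent half-space multiplies both $p$ and the measure $\dd\xi$ by $\rho$. So in a chart, \eqref{W0} has the density $W(\alpha(x,0))\dd x$.

\section{Eigenvalue counts follow from positive commutators}\label{S:matrix}

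In this section $\cA$ may be any compact subset of a Euclidean space. A \emph{symbol} is a matrix function $b(\alpha,\xi)$ such that $\alpha\mapsto b(\alpha,\cdot)$ is Lipschitz from $\cA$ to $C^N(\T^n)$ for every $N$. Put $\check b(\alpha,k)=\int_{\T^n}\mathrm e^{ik\cdot\xi}b(\alpha,\xi)\dbar\xi$. We fix a Hermitian $m\times m$ symbol $a$ with the following property, which is a special case of Ivrii's microhyperbolicity \cite{Iv1}.

\begin{assumptionT}
For each $\xi\in\T^n$, either $a(\alpha,\xi)$ is invertible for all $\alpha$, or there is a unit vector $e$ such that the $\xi$-derivative $\partial_ea(\alpha,\xi)$ is positive definite for all $\alpha$.
\end{assumptionT}

Under (T), the matrix $a(\alpha,\xi)$ is invertible for almost every $\xi$: in the second case its eigenvalues increase strictly in the direction $e$. For $B\subseteq\Z^n$, let $\partial B$ be the set of points of $B$ that have a neighbour outside $B$.

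\begin{theorem}\label{T:matrix}
Let $B\subseteq\Z^n$ be finite, let $\alpha_k\in\cA$ for $k\in B$, and let $H$ be a Hermitian matrix on $\ell^2(B;\C^m)$. Put
\[
\cM=\#\partial B+\sum_{\substack{k,l\in B\\|k-l|=1}}|\alpha_k-\alpha_l|+\sum_{k,l\in B}|H(k,l)-\check a(\alpha_k,k-l)| .
\]
Then, with a constant that depends only on $a$,
\[
\Bigl|n_-(H)-\sum_{k\in B}\int_{\T^n}n_-(a(\alpha_k,\xi))\dbar\xi\Bigr|\lesssim\cM .
\]
\end{theorem}

\subsection{A calculus with summable errors}
We may assume $B\neq\emptyset$. Adjoin to $\cA$ one further point $*$ of the ambient space. Put $\alpha_k=*$ for $k\notin B$, and $a(*,\cdot)=0$. From now on symbols are defined on $\cA\cup\{*\}$, and $\Op(b)$ is the operator on $\ell^2(\Z^n)$ with matrix $\check b(\alpha_k,k-l)$.

Let $E_0(k,l)=H(k,l)-\check a(\alpha_k,k-l)$ on $B\times B$, and $E_0=0$ elsewhere. Define
\begin{gather*}
\mu_1(k)=\sum_l\bigl(|E_0(k,l)|+|E_0(l,k)|\bigr),\qquad
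\mu_0(k)=\min(1,\mu_1(k))+\sum_{|l-k|=1}|\alpha_k-\alpha_l|,
\end{gather*}
and let $\mu$ be the convolution of $\mu_0$ with $\la\cdot\ra^{-n-1}$. Then $\mu_0\le\mu$, $0<\mu\lesssim1$ and $\sum\mu\lesssim\cM$. Moreover,
\begin{equation}\label{mu}
\mu(l)\lesssim\la k-l\ra^{n+1}\mu(k),\qquad|\alpha_k-\alpha_l|\lesssim\la k-l\ra^{n+2}\mu(k),
\end{equation}
the latter by summing along a lattice path. Write $\|u\|_\mu^2=\sum\mu|u|^2$. Each $\Op(b)$ is bounded on $\ell^1$, $\ell^2$, $\ell^\infty$ and for $\|\cdot\|_\mu$.

Call an operator $E$ \emph{negligible} if $|E(k,l)|\le C_N\mu(k)\la k-l\ra^{-N}$ for all $N$. All such constants below are independent of $B$, $(\alpha_k)$ and $H$. By \eqref{mu}, negligible operators are stable under adjoints and under composition with $\Op(b)$ or with bounded functions. They satisfy
\begin{equation}\label{negl}
\sum_{k,l}|E(k,l)|\lesssim\cM,\qquad|(Eu\,|\,v)|\lesssim\|u\|_\mu\|v\|_\mu,\qquad\|Eu\|_2\lesssim\|u\|_\mu .
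\end{equation}
The first bound also controls the trace norm. We write $\equiv$ for equality modulo negligible operators. Replacing $\alpha_l$ by $\alpha_k$ in the matrix entries and using \eqref{mu} gives
\begin{equation}\label{calc}
\Op(b)\Op(b')\equiv\Op(bb'),\qquad\Op(b)^*\equiv\Op(b^*).
\end{equation}
The bounds \eqref{negl} for these errors involve a number of derivatives of the symbols that depends only on $n$. Applying \eqref{calc} to the square root of $b-c/2$, we obtain G\aa rding's inequality:
\begin{equation}\label{garding}
b=b^*\ge c>0\quad\Longrightarrow\quad\Re\Op(b)\ge c/2-C\mu .
\end{equation}

\begin{definition}
Let $b(*,\cdot)=1$. A \emph{model} of $b$ is an operator $T\equiv\Op(b)$ with $\Re T\gtrsim\mu$.
\end{definition}

For a model $T$, the operator $T-1$ is of trace class and $T$ is injective. So $T$ is invertible and its spectrum lies in the open right half-plane. With the principal branch of the logarithm, put
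\[
\Theta(T)=\Im\tr\log T,\qquad\theta(b)=\sum_{k\in B}\int_{\T^n}\Im\tr\log b(\alpha_k,\xi)\dbar\xi .
\]
We use $\theta(b)$ only if $\Re b\ge0$ and $b(\alpha,\cdot)$ is invertible almost everywhere. Along a path of models that is differentiable in trace norm, $\frac{\mathrm d}{\mathrm ds}\tr\log T_s=\tr(\dot T_sT_s^{-1})$.

\begin{lemma}\label{L:ell}
There is an integer $L=L(n)\geq1$ with the following property. Let $b$ and $r$ belong to a bounded set of symbols, with $b(*,\cdot)=1$, $r(*,\cdot)=0$ and $|b^{-1}|\lesssim\tau^{-1}$, where $0<\tau\le1$. If $T=\Op(b)+C_1\mu$ satisfies $\Re T\ge\mu$, then
\[
\Bigl|\tr(\Op(r)T^{-1})-\sum_{k\in B}\int_{\T^n}\tr(rb^{-1})(\alpha_k,\xi)\dbar\xi\Bigr|\lesssim\tau^{-L}\cM .
\]
\end{lemma}

\begin{proof}
By \eqref{calc}, $\Op(b^{-1})T=1+E$, where $E$ satisfies \eqref{negl} with constants $O(\tau^{-L_0})$ and $L_0=L_0(n)$. Hence $\|u\|_2\lesssim\tau^{-L_0}(\|Tu\|_2+\|u\|_\mu)$. Since $\|u\|_\mu^2\le\|Tu\|_2\|u\|_2$, we get $\|T^{-1}\|\lesssim\tau^{-2L_0}$. Now insert $T^{-1}=\Op(b^{-1})-ET^{-1}$, and use \eqref{calc} and the trace norm bound.
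\end{proof}

\subsection{Absorbing part of the frequencies}
Choose real functions $\chi_j\in C^\infty(\T^n)$, indexed by a finite set $I$, with $\sum\chi_j^2=1$. We take their supports so small that, for each $j$, the same alternative of (T) holds, with the same $e$, on all supports that meet $\supp\chi_j$. For $S\subseteq I$ define
\[
b_S=ia+\sum_{j\notin S}\chi_j^2\quad\text{on }\cA,\qquad b_S(*,\cdot)=1 .
\]
Let $Z_Su=\bigl((\chi_j(D)\ind_Bu)_{j\notin S},\,\ind_{\Z^n\setminus B}u\bigr)$. Then $\Op(\Re b_S)\equiv Z_S^*Z_S$, so
\begin{equation}\label{Z}
\Op(b_S)\equiv i\Op(a)+Z_S^*Z_S\qquad\text{and}\qquad\Re\Op(b_S)\ge-C\mu .
\end{equation}
Hence $\Op(b_S)+C_1\mu$ is a model of $b_S$ if $C_1$ is large.

Call $S$ \emph{small} if there is $j\in I$ such that $\supp\chi_j$ meets $\supp\chi_{j'}$ for all $j'\in S$. Outside the supports indexed by $S$ we have $\Re b_S=1$. Thus, if $S$ is small, either $b_S$ is invertible everywhere, or there are $e$ and $c,C_0>0$ with
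\begin{equation}\label{chiral}
\partial_ea+C_0\Re b_S\ge c\quad\text{on }(\cA\cup\{*\})\times\T^n .
\end{equation}

\begin{lemma}\label{L:green}
Let $S,S'\subseteq I$. If $T$ is a model of $b_S$ or of $b_S\oplus b_{S'}$, then $|T^{-1}(k,l)|\lesssim1$ for all $k,l$. If $T'$ is another model of the same symbol, then $|\Theta(T)-\Theta(T')|\lesssim\cM$.
\end{lemma}

\begin{proof}
Let $u=T^{-1}f$ with $\|f\|_1=1$, and put $X=\|u\|_\infty$. Then $\|u\|_\mu^2\lesssim\Re(Tu\,|\,u)\le X$. Let $u_1$ and $f_1$ be the components that belong to $b_S$; the other components are treated alike. Since $\sum\chi_j^2=1$, the first claim follows once we show $\|v\|_\infty\lesssim1+X^{1/2}$ for each $v=\chi_j(D)u_1$.

Let $S_j$ consist of those $j'\in S$ for which $\supp\chi_{j'}$ meets $\supp\chi_j$. This set is small, and $b:=b_{S_j}$ satisfies $b\chi_j=b_S\chi_j$. By \eqref{calc},
\[
\Op(b)v=\chi_j(D)f_1+Eu
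\]
with $E$ negligible. If $b$ is invertible, apply $\Op(b^{-1})$ to get $\|v\|_\infty\lesssim1+\|u\|_\mu$, as required.

Otherwise $b$ satisfies \eqref{chiral}. With $Z=Z_{S_j}$, it follows from \eqref{Z} and \eqref{negl} that
\begin{equation}\label{test}
|(i\Op(a)v\,|\,\phi v)+(Zv\,|\,Z\phi v)|\lesssim X\qquad\text{whenever }|\phi|\le2 .
\end{equation}
Taking $\phi=1$ and real parts gives $\|Zv\|_2^2\lesssim X$. Now fix $l\in\Z^n$ and, for small $\eps>0$, let
\[
\phi(k)=\arctan(\eps\,e\cdot(k-l)),\qquad\gamma(k)=\eps^{1/2}\la\eps\,e\cdot(k-l)\ra^{-1}.
\]
The function $\la\cdot\ra$ is $1$-Lipschitz and at least $1$. This gives $|\gamma(k)-\gamma(k')|\le\eps|k-k'|\gamma(k')$ and
\[
|\phi(k)-\phi(k')-\gamma(k)\gamma(k')\,e\cdot(k-k')|\lesssim\eps\,\gamma(k)\gamma(k')\la k-k'\ra^3 .
\]
Consequently $\|[Z,\phi]v\|_2\lesssim\|\gamma v\|_2$ and $\|[Z,\gamma]v\|_2\lesssim\eps\|\gamma v\|_2$, and
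\[
i[\phi,\Op(a)]=-\gamma\Op(\partial_ea)\gamma+\gamma R\gamma\qquad\text{with }\|R\|\lesssim\eps .
\]
Since $\Op(a)^*\equiv\Op(a)$, we have
\[
2\Re(i\Op(a)v\,|\,\phi v)=\Re(i[\phi,\Op(a)]v\,|\,v)+O(X).
\]
So \eqref{test} yields
\[
|\Re(\Op(\partial_ea)\gamma v\,|\,\gamma v)|\lesssim X+X^{1/2}\|\gamma v\|_2+\eps\|\gamma v\|_2^2 .
\]
Also $\|Z\gamma v\|_2^2\lesssim X+\eps^2\|\gamma v\|_2^2$. We apply \eqref{garding} to the symbol in \eqref{chiral} and obtain
\[
\|\gamma v\|_2^2\lesssim X+X^{1/2}\|\gamma v\|_2+\eps\|\gamma v\|_2^2 .
\]
For a small fixed $\eps$ this gives $\eps|v(l)|^2\le\|\gamma v\|_2^2\lesssim X$. The first claim follows.

The operators $T_s=(1-s)T+sT'$ are models with uniform constants, and $T'-T$ is negligible. By the first claim and \eqref{negl}, $|\tr((T'-T)T_s^{-1})|\lesssim\cM$. Integration in $s$ gives the second claim.
\end{proof}

\begin{lemma}\label{L:small}
If $S$ is small and $T$ is a model of $b_S$, then $|\Theta(T)-\theta(b_S)|\lesssim\cM$.
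\end{lemma}

\begin{proof}
By Lemma~\ref{L:green} it suffices to treat $T=\Op(b_S)+C_1\mu$ for one large $C_1$. Put $\Delta(b)=\Theta(\Op(b)+C_1\mu)-\theta(b)$.

\textbf{Step 1}: invertible symbols. Suppose that $b$ is invertible, $\Re b\ge0$ and $\Re\Op(b)\ge-C\mu$. The symbols $(1-s)b+s$, $0\le s\le1$, have the same properties, uniformly in $s$. By Lemma~\ref{L:ell} with $r=1-b$, the derivative of $\Delta$ along this path is $O(\cM)$. Since $\Delta(1)=0$, we get $|\Delta(b)|\lesssim\cM$.

\textbf{Step 2}: symbols with \eqref{chiral}. Let $b=b_S$. With $L$ from Lemma~\ref{L:ell}, put
\[
b^\tau=\sum_{j=0}^L\frac{(-i\tau)^j}{j!}\partial_e^jb,\qquad T^\tau=\Op(b^\tau)+C_1\mu .
\]
Then $\Re b^\tau=(1-C_0\tau)\Re b+\tau s^\tau$. The symbols $s^\tau=\partial_ea+C_0\Re b+O(\tau)$ form a bounded set, and $s^\tau\ge c/2$ for $\tau\le\tau_0$ if $\tau_0$ is small. For these $\tau$ we thus have $\Re b^\tau\ge c\tau/2$. By \eqref{Z} and \eqref{garding} we also have $\Re\Op(b^\tau)\ge-C\mu$.

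Conjugating $T^\tau$ by the unitary function $\mathrm e^{is\,e\cdot k}$ translates its symbol by $se$ and does not change $\tr\log T^\tau$. Differentiation in $s$ gives
\[
\tr\bigl(\Op(\partial_eb^\tau)(T^\tau)^{-1}\bigr)=0 .
\]
Likewise $\int_{\T^n}\tr(\partial_eb^\tau\,(b^\tau)^{-1})\dbar\xi=0$ for $\tau>0$, because $\tr\log b^\tau$ is periodic. Now
\[
\partial_\tau b^\tau=-i\partial_eb^\tau+\tau^Lr,\qquad r=\frac{i(-i)^L}{L!}\,\partial_e^{L+1}b .
\]
So only the term $\tau^Lr$ contributes to $\partial_\tau\Delta(b^\tau)$, and Lemma~\ref{L:ell} gives $|\partial_\tau\Delta(b^\tau)|\lesssim\cM$ on $(0,\tau_0]$. Step 1 applies to $b^{\tau_0}$. Finally $\Delta(b^\tau)\to\Delta(b)$ as $\tau\to0$, where we use dominated convergence for $\theta$.
\end{proof}

\begin{lemma}\label{L:all}
The conclusion of Lemma~\ref{L:small} holds for every $S\subseteq I$.
\end{lemma}

\begin{proof}
We use induction on $\#S$. If $S$ is not small, it contains $j$ and $j'$ such that $\chi_j$ and $\chi_{j'}$ have disjoint supports. Choose a real $\vartheta\in C^\infty(\T^n)$ that equals $0$ on $\supp\chi_j$ and $\pi/2$ on $\supp\chi_{j'}$. Let $U(\xi)$ be the rotation of $\C^m\oplus\C^m$ by the angle $\vartheta(\xi)$. It commutes with $b_S\oplus b_S$, and it conjugates $\chi_j^2\oplus\chi_{j'}^2$ into $(\chi_j^2+\chi_{j'}^2)\oplus0$. Hence
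\[
U\,(b_{S\setminus\{j\}}\oplus b_{S\setminus\{j'\}})\,U^*=b_{S\setminus\{j,j'\}}\oplus b_S .
\]
In particular, $\theta$ takes the same value on the two direct sums.

Let $T_{S'}$ denote a model of $b_{S'}$. The unitary operator $U(D)$ and its inverse are bounded for $\|\cdot\|_\mu$. By \eqref{calc}, $U(D)(T_{S\setminus\{j\}}\oplus T_{S\setminus\{j'\}})U(D)^*$ is therefore a model of the right-hand side. Lemma~\ref{L:green} gives
\[
\Theta(T_{S\setminus\{j\}})+\Theta(T_{S\setminus\{j'\}})=\Theta(T_{S\setminus\{j,j'\}})+\Theta(T_S)+O(\cM).
\]
Three of the four sets are covered by the induction hypothesis, and the claim for $S$ follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:matrix}]
Let $H_0$ be the compression of $\Re\Op(a)$ to $\ell^2(B)$. Schur's test gives $\pm(H-H_0)\le\mu_1$. We have $\mu_1\le\mu$ except at $O(\cM)$ points. Restricting to vectors that vanish at these points, we find
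\[
n_-(H_0+\mu)-C\cM\le n_-(H)\le n_-(H_0-\mu)+C\cM .
\]
So it suffices to treat $H'=H_0\pm\mu$.

The operator $T=(\mu+iH')\oplus(1+\mu)$ on $\ell^2(B)\oplus\ell^2(\Z^n\setminus B)$ is a model of $b_I$, and $b_I=ia$ on $\cA$. Let $y_j$ be the eigenvalues of $\mu^{-1/2}H'\mu^{-1/2}$. Following the determinant of $\mu+isH'$ from $s=0$ to $s=1$ shows that $\Theta(T)=\sum\arctan y_j$. By Lemma~\ref{L:green},
\[
\sum_j\frac{1-iy_j}{1+y_j^2}=\tr(\ind_B\,\mu\,T^{-1})=O(\cM).
\]
With $\operatorname{sgn}0=1$, we have the elementary bound
\[
\Bigl|\frac\pi2\operatorname{sgn}y-\arctan y-\frac y{1+y^2}\Bigr|\lesssim\frac1{1+y^2}.
\]
Hence $\Theta(T)=\frac\pi2(m\#B-2n_-(H'))+O(\cM)$. On the other hand,
\[
\theta(b_I)=\frac\pi2\sum_{k\in B}\int_{\T^n}\bigl(m-2n_-(a(\alpha_k,\xi))\bigr)\dbar\xi .
\]
Lemma~\ref{L:all} with $S=I$ completes the proof.
\end{proof}

\section{Systems on Lipschitz domains}\label{S:Lip}

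\begin{theorem}\label{T:Lip}
Under \eqref{K}, the estimate \eqref{main1} holds.
\end{theorem}

We return to the set $\cA$ of Section~\ref{S:charts}. We shall dilate $\Omega$ so that the spectral parameter becomes a small constant $\kappa\in(0,1)$, independent of $\lambda$. Once $\kappa$ is fixed, constants may depend on it.

\subsection{Trial functions for constant coefficients}
Fix an even function $\beta\geq 0$ in $C_c^\infty((-\frac14,\frac14)^n)$ of product form, with integral one. Then $\hat\beta>0$ on $[-\pi,\pi]^n$. For $u$ on $\HH$ and $\alpha=(A,\rho)\in\cA$ put
\[
Su(k)=\int u(x,0)\beta(x-k)\dd x,\qquad Q_\alpha[u]=\int_\HH A\nabla u\cdot\overline{\nabla u}-\kappa\rho\int|u(x,0)|^2\dd x .
\]
By homogeneity there are $0<c_1<c_2$, independent of $\kappa$, such that
\[
p_A(\xi,s)<\kappa\rho\ \text{ if }|\xi|,|s|\le c_1\kappa,\qquad p_A(\xi,0)\ge2\kappa\rho\ \text{ if }|\xi|\ge c_2\kappa .
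\]
To remove the singularity at $\xi=0$, choose $\psi\in C_c^\infty(\{|\xi|<c_1\kappa/2\})$ with $0\le\psi\le c_1\kappa$ and $\psi(0)>0$. Suppressing $\alpha$, let $q(\xi)=p_A(\xi,\psi(\xi))-\kappa\rho$ and
\[
h(\xi)=\Bigl(\sum_{l\in\Z^n}(\hat\beta^2q^{-1})(\xi+2\pi l)\Bigr)^{-1},\qquad z=\hat\beta\,q^{-1}h .
\]

\begin{lemma}\label{L:h}
If $\kappa$ is small, then $h$ extends to a Hermitian symbol and $z$ to a Schwartz function, both smooth in $\alpha$. If $g\ge0$ is a symbol supported in $\{|\xi|\le c_1\kappa/2\}$, then $a=h-g$ satisfies \textup{(T)}, and
\[
\int_{\T^n}n_-(a(\alpha,\xi))\dbar\xi=\kappa^nW(\alpha).
\]
\end{lemma}

\begin{proof}
If $\dist(\xi,2\pi\Z^n)\ge c_2\kappa$, all matrices $q(\xi+2\pi l)$ are positive definite. So $h$ is smooth and positive definite there.

For $|\xi|<2c_2\kappa$, let $g_0$ be the sum of the terms with $l\ne0$. It is bounded in $C^1$ uniformly in $\kappa$, while $|q|\lesssim\kappa$. Thus
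\[
h=q(\hat\beta^2+g_0q)^{-1}\qquad\text{and}\qquad z=\hat\beta(\hat\beta^2+g_0q)^{-1}
\]
are smooth in this ball. Outside the ball, $q$ is invertible and $z$ inherits the decay of $\hat\beta$.

The Hermitian matrices $q(\hat\beta^2+sg_0q)^{-1}$, $0\le s\le1$, have constant rank. So $h$ has the same inertia as $q$, and hence as $p_A(\xi,0)-\kappa\rho$. In particular, $h$ is negative definite for $|\xi|\le c_1\kappa$, and subtracting $g$ does not change the inertia. This gives the integral formula.

It remains to check (T) in the shell $c_1\kappa\le|\xi|\le c_2\kappa$, where $\psi$ and $g$ vanish. For $e=\xi/|\xi|$, Euler's identity gives $\partial_eh=p_A(e,0)+O(\kappa)$. This is positive definite if $\kappa$ is small.
\end{proof}

Define the matrix functions
\[
\Phi_\alpha(x,t)=\int_{\R^n}\mathrm e^{ix\cdot\xi}\,\mathrm e^{-tM_A(\xi,\psi(\xi))}z(\xi)\dbar\xi,\qquad\Xi_\alpha=\psi(D_x)^2\Phi_\alpha .
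\]
They are Schwartz functions on $\overline\HH$, and they depend smoothly on $\alpha$. The periodization of $\hat\beta z$ is the identity matrix, and $qz=\hat\beta h$. Together with \eqref{ode} and Plancherel's theorem this gives, for $c\in\C^m$ and $u\in W^{1,2}(\HH)$,
\begin{equation}\label{frozen}
S\Phi_\alpha(k)=\delta_{k0},\qquad Q_\alpha(\Phi_\alpha c,u)=\sum_k\check h(\alpha,k)c\cdot\overline{Su(k)}-(\Xi_\alpha c\,|\,u)_{L^2(\HH)} .
\end{equation}
With $\hat\Phi_\alpha$ the Fourier transform in $x$, let
\[
g_1=\psi^2\int_0^\infty\hat\Phi_\alpha^*\hat\Phi_\alpha\dd t,\qquad g_2=\psi^4\int_0^\infty(1+t)^2\hat\Phi_\alpha^*\hat\Phi_\alpha\dd t .
\]
Both are admissible choices for $g$ in Lemma~\ref{L:h}. By \eqref{frozen}, the Gram matrix for $Q_\alpha$ of the lattice translates of $\Phi_\alpha$ is the Toeplitz matrix with symbol $h-g_1$. The Gram matrix in $L^2(\HH)$ of the translates of $(1+t)\Xi_\alpha$ has symbol $g_2$.

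\subsection{Reduction to a matrix}
Cover $\Gamma$ by finitely many open balls $O_j$ centred on $\Gamma$, each so small that a large multiple of it lies in a chart $\Psi_j$. A monotone function is differentiable almost everywhere. So we can choose the radii such that $\Sigma=\bigcup\partial O_j$ satisfies
\begin{equation}\label{cut}
\sigma(\{X\in\Gamma:\dist(X,\Sigma)<s\})\lesssim s\qquad(s>0).
\end{equation}
The open sets $U_j=O_j\setminus\bigcup_{i<j}\overline{O_i}$ are disjoint and cover $\Gamma$ up to a null set.

It suffices to consider large $\lambda$. Put $\delta=\kappa/\lambda$ and dilate everything by $\delta^{-1}$, keeping the notation. By \eqref{count}, $\cN(\lambda)=n_-(Q)$ for $Q=\fra-\kappa\|\cdot\|_\Gamma^2$. In this section we write $\cM=\delta^{-n}\omega(\delta)$, so that $\cM\ge\delta^{1-n}$.

In the $j$-th chart consider the cells and boxes
\[
C_k=k+[-\tfrac12,\tfrac12)^n,\qquad D(k,r)=(k+[-r-1,r+1]^n)\times[0,r+1].
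\]
Let $B_j^+$ be the set of $k\in\Z^n$ for which $\Psi_j(C_k\times\{0\})$ meets $U_j$. Let $B_j\subseteq B_j^+$ be the set of $k$ with $\Psi_j(D(k,0))\subseteq U_j$. For $k\in B_j$, let $r_k$ be the largest integer with $\Psi_j(D(k,r_k))\subseteq U_j$, and let $D_j$ be the union of these boxes.

The point $\Psi_j(k,0)$ has distance $O(1+r_k)$ from $\Sigma$ if $k\in B_j$, and distance $O(1)$ if $k\in B_j^+\setminus B_j$. Also $r_k=0$ on $\partial B_j$. Hence \eqref{cut} implies
\begin{equation}\label{few}
\#(B_j^+\setminus B_j)+\#\partial B_j+\sum_{k\in B_j}(1+r_k)^{-2}\lesssim\delta^{1-n}.
\end{equation}

Let $S_j$ be the operator $S$ in the $j$-th chart, and put
\[
V_0=\{u\in W^{1,2}(\Omega):S_ju=0\text{ on }B_j^+\text{ for all }j\}.
\]
The trace and Poincar\'e inequalities on $C_k\times(0,1)$ give $\|u\|_\Gamma\lesssim\|\nabla u\|_2$ on $V_0$, with a constant independent of $\kappa$ and $\delta$. By \eqref{Kdelta} we can now fix $\kappa$ so small that Lemma~\ref{L:h} applies and, for small $\delta$,
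\begin{equation}\label{V0}
\|\nabla u\|_2^2+\|u\|_\Gamma^2\lesssim Q[u]\qquad(u\in V_0).
\end{equation}

For $k\in B_j$ put $\alpha_k=\int_{C_k}\alpha(x,0)\dd x\in\cA$. Let $\Phi_k$ and $\Xi_k$ be the translates by $k$ of $\Phi_{\alpha_k}$ and $\Xi_{\alpha_k}$. Choose a cutoff $0\le\zeta_k\le1$ with $|\nabla\zeta_k|\lesssim1$ that equals one where $\max(|x-k|_\infty,t)\le r_k+\frac14$ and vanishes where this maximum is at least $r_k+\frac12$. At $t=0$ it is constant on the support of each $\beta(\cdot-l)$.

Transplant $\phi_k=\zeta_k\Phi_k$ to $\Omega$, where it is supported in $U_j$. On the disjoint union $B$ of the sets $B_j$, define
\[
R:\ell^2(B)\to W^{1,2}(\Omega),\qquad Rv=\sum_k\phi_kv_k .
\]
By \eqref{frozen}, $S_jRv=v$ on $B_j$.

All errors will be expressed through the bounded functions
\[
\epsilon_k(x,t)=\la(x-k,t)\ra^{-n-3}\bigl(|\alpha(x,t)-\alpha_k|\ind_{D(k,r_k)}+\ind_{\{|(x-k,t)|\ge r_k\}}\bigr)
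\]
and the numbers $\nu_k=\int_\HH\epsilon_k+\int_{\R^n}\epsilon_k(\cdot,0)$. In the dilated chart, subdividing segments gives
\begin{gather*}
|\alpha(x,t)-\alpha(y,0)|\lesssim\la(x-y,t)\ra\,\omega(\delta)+|\nabla\varphi(x)-\nabla\varphi(y)|,\\
\|\nabla\varphi(\cdot+y)-\nabla\varphi\|_1\lesssim\la y\ra\cM .
\end{gather*}
Since $\#B_j\lesssim\delta^{-n}$, these bounds and \eqref{few} yield
\begin{equation}\label{sum}
\sum_{k\in B_j}\nu_k+\sum_{k,l\in B_j}\frac{|\alpha_k-\alpha_l|}{\la k-l\ra^{n+2}}+\sum_{k\in B_j}\int_{C_k}|\alpha(x,0)-\alpha_k|\dd x\lesssim\cM .
\end{equation}

Define Hermitian matrices on $\ell^2(B)$ by
\[
(Hv\,|\,v)=Q[Rv],\qquad(Kv\,|\,v)=\sum_j\Bigl\|(1+t)\sum_{k\in B_j}\Xi_kv_k\Bigr\|_{L^2(\HH)}^2+\sum_k\nu_k|v_k|^2 .
\]
Both are block diagonal, with one block for each $B_j$.

\begin{lemma}\label{L:reduce}
There is a constant $C_2$, independent of $\lambda$, such that
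\[
n_-(H)\le\cN(\lambda)\le n_-(H-C_2K)+O(\delta^{1-n}).
\]
\end{lemma}

\begin{proof}
The first inequality follows by restricting $Q$ to the range of $R$.

Let $u\in V_0$, $k\in B_j$ and $c\in\C^m$. In $Q(\phi_kc,u)$, replace $\alpha$ by $\alpha_k$ and move $\zeta_k$ from $\Phi_k$ to $u$. This produces $Q_{\alpha_k}(\Phi_kc,\zeta_ku)$. We have $S(\zeta_ku)=0$, so by \eqref{frozen} this equals $-(\Xi_kc\,|\,\zeta_ku)$. Finally, replace $\zeta_k$ by $\ind_{D_j}$. As $\Phi_k$ and $\Xi_k$ decay rapidly, the errors of these three steps are controlled by $\epsilon_k$:
\begin{multline*}
|Q(\phi_kc,u)+(\Xi_kc\,|\,u)_{L^2(D_j)}|\\
\lesssim|c|\int_{D_j}\epsilon_k\Bigl(|\nabla u|+\frac{|u|}{1+t}\Bigr)+|c|\int_{D_j\cap\{t=0\}}\epsilon_k|u| .
\end{multline*}
Since $\sum_k\epsilon_k\lesssim1$, we have $(\sum\epsilon_k|v_k|)^2\lesssim\sum\epsilon_k|v_k|^2$. The set $D_j$ is a union of vertical segments that start at $t=0$, so \eqref{hardy} applies on it. Summing over $k$ and using \eqref{V0}, we obtain
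\[
|Q(Rv,u)|\lesssim(Kv\,|\,v)^{1/2}\,Q[u]^{1/2}.
\]
Therefore $Q[Rv+u]\ge((H-C_2K)v\,|\,v)$ for all $v\in\ell^2(B)$ and $u\in V_0$. So the restriction of $Q$ to $\operatorname{ran}R\oplus V_0$ has index at most $n_-(H-C_2K)$. Because $S_jRv=v$ on $B_j$, this subspace has codimension at most $m\sum_j\#(B_j^+\setminus B_j)$. Now use \eqref{few}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Lip}]
Let $k,l\in B_j$. In the entry $H(k,l)$, replace $\alpha$ by $\alpha_k$ and remove both cutoffs. The error is at most a constant times
\[
\int_\HH\bigl(\epsilon_k\la x-l\ra^{-n-1}+\epsilon_l\la x-k\ra^{-n-1}\bigr)
\]
plus the same integral over $\{t=0\}$. Next replace $\Phi_{\alpha_l}$ by $\Phi_{\alpha_k}$, at the cost $O(|\alpha_k-\alpha_l|\la k-l\ra^{-n-2})$. What remains is $(\check h-\check g_1)(\alpha_k,k-l)$. Similarly,
\[
K(k,l)=\check g_2(\alpha_k,k-l)+\nu_k\delta_{kl}+O(|\alpha_k-\alpha_l|\la k-l\ra^{-n-2}).
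\]
By \eqref{sum}, the sum of all these errors over $k$ and $l$, including the terms $\nu_k$, is $O(\cM)$.

We apply Theorem~\ref{T:matrix} to each block of $H$ with the symbol $h-g_1$, and to each block of $H-C_2K$ with the symbol $h-g_1-C_2g_2$. Neither symbol depends on $\lambda$. By Lemma~\ref{L:h}, \eqref{few} and \eqref{sum}, both $n_-(H)$ and $n_-(H-C_2K)$ equal
\[
\kappa^n\sum_{k\in B}W(\alpha_k)+O(\cM)=\kappa^n\delta^{-n}W_0+O(\cM).
\]
Here we used that $W$ is Lipschitz. Since $\kappa/\delta=\lambda$ and $\cM\lesssim\lambda^n\omega(1/\lambda)$, Lemma~\ref{L:reduce} gives \eqref{main1}.
\end{proof}

\begin{corollary}[Sharp remainder]\label{C:sharp}
If $\Gamma$ has finite total curvature and $A$ is Lipschitz, then $\cN(\lambda)=W_0\lambda^n+O(\lambda^{n-1})$.
\end{corollary}

\begin{proof}
For $v\in BV(\R^n)$ one has $\|v(\cdot+y)-v\|_1\le|y|\,|Dv|(\R^n)$. So $\omega(s)\lesssim s$.
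\end{proof}

\section{The second term}\label{S:second}

Throughout this section $A$ is constant and $\Gamma$ has finite total curvature. In a chart we write $v=\nabla\varphi$.

We use the following facts on bounded $BV$-functions \cite[Ch.~3, in particular Thms.~3.78 and 3.108]{AFP}. The jump set $J_v$ is countably $(n-1)$-rectifiable. At each of its points, $v$ blows up in $L^1_{\mathrm{loc}}$ to a step function with values $v^\pm$ and normal $n_v$. One has
\[
Dv=\tilde Dv+(v^+-v^-)\otimes n_v\,\cH^{n-1}|_{J_v},
\]
and $v$ has an approximate limit $\tilde v$ at $|\tilde Dv|$-almost every point. The restriction of $v$ to almost every line with a given direction has bounded variation. Its diffuse derivative, its jumps and its one-sided limits are the ones induced by $\tilde Dv$, $J_v$, $\tilde v$ and $v^\pm$.

The edge set $J$ lies above $J_v$. On $\Gamma\setminus J$, the mean curvature measure is given in the chart by
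\begin{equation}\label{H}
\mathsf H=\tr\tilde Dv-\frac{(\tilde Dv)\,\tilde v\cdot\tilde v}{1+|\tilde v|^2}.
\end{equation}
For smooth $\Gamma$ this is the sum of the principal curvatures times $\sigma$.

\begin{theorem}\label{T:second}
There is $W_1\in\R$ such that \eqref{riesz} and \eqref{heat} hold. For the Laplacian it is given by \eqref{W1}.
\end{theorem}

\subsection{A local density for the trace}
Fix a radial function $\eta\geq0$ in $C_c^\infty(\R^{n+1})$ that equals one on the unit ball and is supported in the ball of radius $2$. On the dilated domain $\delta^{-1}\Omega$, with boundary again denoted by $\Gamma$, put $\eta_Y=\eta(\cdot-Y)$ and
\[
\Pi[u]=\int_\Gamma\Bigl|\int_\Gamma u\,\eta_Y\dd\sigma\Bigr|^2\dd\sigma(Y).
\]
This form defines a trace class operator $\Pi$ on $L^2(\Gamma)$, bounded uniformly in $\delta$. Let $N$ be the Dirichlet--to--Neumann operator of the dilated domain. The local trace and Poincar\'e inequalities give $\|u\|_\Gamma^2\lesssim\|\nabla u\|_2^2+\Pi[u]$. By \eqref{Kdelta} there is a new constant $\kappa>0$ with $N+\Pi\ge\kappa$ for small $\delta$. For the Laplacian, $\kappa$ depends only on $n$ and the Lipschitz constants of the charts.

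Fix a real $f\in C_c^\infty((-\infty,\kappa))$. Then $f(N+\Pi)=0$. Differentiating the eigenvalues of $N+s\Pi$ gives the Birman--Solomyak formula
\[
\tr f(N)=-\int_0^1\tr\bigl(\Pi f'(N+s\Pi)\bigr)\dd s .
\]
In terms of the original boundary this reads
\begin{equation}\label{density}
\tr f(\delta N_0)=\delta^{-n}\int_\Gamma e_\delta(Y)\dd\sigma(Y),
\end{equation}
where, with $c$ running through an orthonormal basis of $\C^m$,
\[
e_\delta(Y)=-\sum_c\int_0^1\bigl(f'(N+s\Pi)\,\eta_{Y/\delta}c\,\big|\,\eta_{Y/\delta}c\bigr)\dd s .
\]

By the Helffer--Sj\"ostrand formula \cite[Sec.~2.2]{Da}, $e_\delta(Y)$ is an integral over $s\in[0,1]$ and $z\in\C$ of the numbers
\[
G=\bigl((N+s\Pi-z)^{-1}\eta_{Y/\delta}c\,\big|\,\eta_{Y/\delta}c\bigr).
\]
The weight in this integral has compact support and vanishes to infinite order on $\R$. We may therefore fix $s$, $z$ and $c$, and allow constants to contain a fixed power of $|\Im z|^{-1}$.

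Put
\[
Q=\fra+s\Pi-z\|\cdot\|_\Gamma^2,\qquad g(u)=(\eta_{Y/\delta}c\,|\,u)_\Gamma,\qquad\|u\|_*^2=\|\nabla u\|_2^2+\|u\|_\Gamma^2 .
\]
Taking real and imaginary parts shows that $|Q[u]|\gtrsim\|u\|_*^2$. Let $u$ and $u'$ solve $Q(u,\cdot)=g$ and $Q(\cdot,u')=\bar g$. Then $G=Q(u,u')$. Expanding $Q(u-\phi,u'-\phi')$, we obtain for all $\phi$ and $\phi'$
\begin{equation}\label{var}
\bigl|G-g(\phi')-\overline{g(\phi)}+Q(\phi,\phi')\bigr|\lesssim\|Q(\phi,\cdot)-g\|\,\|Q(\cdot,\phi')-\bar g\| ,
\end{equation}
with the norms dual to $\|\cdot\|_*$.

Now let $\psi$ be a Lipschitz function on $\R^n$ with $\psi(0)=0$. The same definitions make sense for the region above its graph, with base point $0$. We flatten this region to $\HH$, work in the completion of $C_c^\infty(\overline\HH)$ for $\|\cdot\|_*$, and denote the form and the functional by $Q_\psi$ and $g_\psi$. If $\psi$ is a blow-up limit of the boundary, then $Q_\psi$ inherits coercivity from \eqref{Kdelta}. In that case we define $e(\psi)$ by the same integral of $G$. For $\psi(x)=a\cdot x$ we write $e(a)$, $Q_a$ and $g_a$.

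Fix a chart and a continuous function $\chi\ge0$ with compact support in it. Let $\cK$ be the closure of the set of values of $v$ at its Lebesgue points near $\supp\chi$. For the Laplacian, $\cK$ may be any compact set. We write $e_\delta(y)$ for $e_\delta(\Psi(y,0))$, and we put $w(x)=|x|^{1-n}\la x\ra^{-n-2}$. Note that $\int\la x\ra w<\infty$.

\begin{lemma}\label{L:taylor}
\begin{enumerate}[(i)]
\item There is a kernel $k_a(x)$, continuous in $a\in\cK$ and with $|k_a|\lesssim w$, such that for $y\in\supp\chi$ and $a\in\cK$,
\begin{multline*}
\Bigl|e_\delta(y)-e(a)-\int k_a(x)\cdot(v(y+\delta x)-a)\dd x\Bigr|\\
\lesssim\int w(x)|v(y+\delta x)-a|^2\dd x+\delta^{n+1}.
\end{multline*}
The kernel depends only on $A$, $f$ and $\eta$.
\item If $y_\delta\to y_0\in\supp\chi$ and $v(y_\delta+\delta\,\cdot)\to\nabla\psi_0$ in $L^1_{\mathrm{loc}}$, where $\psi_0(0)=0$, then $e_\delta(y_\delta)\to e(\psi_0)$.
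\end{enumerate}
\end{lemma}

\begin{proof}
Let $\psi(x)=\delta^{-1}(\varphi(y+\delta x)-\varphi(y))$. Up to a distance comparable to $\delta^{-1}$ from the base point, the dilated domain is the region above the graph of $\psi$. Let $\zeta$ and $\tilde\zeta$ be cutoffs at this scale, with $\tilde\zeta=1$ within distance $4$ of $\supp\zeta$. By \eqref{hardy}, $\|\tilde\zeta u\|_*\lesssim\|u\|_*$. For $\phi$ supported in $\supp\zeta$ we have
\begin{equation}\label{local}
Q(\phi,u)-g(u)=Q_\psi(\phi,\tilde\zeta u)-g_\psi(\tilde\zeta u).
\end{equation}

(i) Let $\Phi$ and $\Phi'$ solve $Q_a(\Phi,\cdot)=g_a$ and $Q_a(\cdot,\Phi')=\bar g_a$. Let $(\tilde A,\rho)$ be the flattened coefficients for the slope $a$, and put $\eta_a(x)=\eta(x,a\cdot x)$. By \eqref{ode},
\[
\hat\Phi(\xi,t)=\mathrm e^{-tM_{\tilde A}(\xi,0)}\bigl(p_{\tilde A}(\xi,0)+s\rho^3|\hat\eta_a(\xi)|^2-z\rho\bigr)^{-1}\rho\,\hat\eta_a(\xi)\,c ,
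\]
and $\Phi'$ is given by the same formula with $\bar z$.

These functions decay rapidly in $\xi$. For $|\xi|\le1$ and every multi-index $\gamma$, the $\gamma$-th derivative of $\hat\Phi(\xi,0)-\hat\Phi(0,0)$ is $O(|\xi|^{1-|\gamma|})$. The $\gamma$-th derivative of $\mathrm e^{-tM}$ is $O(|\xi|^{-|\gamma|}\mathrm e^{-c't|\xi|})$ with $c'>0$. A dyadic decomposition in $\xi$ therefore gives, for $\Phi$ and $\Phi'$,
\begin{equation}\label{decay}
|\Phi|\lesssim\la(x,t)\ra^{-n},\qquad|\nabla\Phi|\lesssim\la(x,t)\ra^{-n-1},\qquad|\Phi(x,0)|\lesssim\la x\ra^{-n-1}.
\end{equation}
In particular, $\|(1-\zeta)\Phi\|_*^2\lesssim\delta^{n+1}$, and $Q_\psi(\zeta\Phi,\zeta\Phi')=Q_\psi(\Phi,\Phi')+O(\delta^{n+1})$.

Put $\mathcal E=\int w|\nabla\psi-a|^2$. The integrands of $Q_\psi$ and $g_\psi$ depend smoothly on the values of $\nabla\psi$ and on increments $\psi(x)-\psi(x')$ with $|x-x'|\le2$. Such an increment is an integral of $\nabla\psi$ along a segment. In $Q_\psi$ both endpoints are integration variables. In $g_\psi$ we have $x'=0$, and polar coordinates produce the weight $|x|^{1-n}$ on $\{|x|\le2\}$.

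By \eqref{decay} and the Cauchy--Schwarz inequality, $(Q_\psi-Q_a)(\Phi,\cdot)$ and $g_\psi-g_a$ thus have norm $O(\mathcal E^{1/2})$, and the same holds for $\Phi'$. By \eqref{local}, the right-hand side of \eqref{var} with $\phi=\zeta\Phi$ and $\phi'=\zeta\Phi'$ is $O(\mathcal E+\delta^{n+1})$. Hence
\[
G=g_\psi(\Phi')+\overline{g_\psi(\Phi)}-Q_\psi(\Phi,\Phi')+O(\mathcal E+\delta^{n+1}).
\]
Apply Taylor's formula to the integrands on the right, around $\psi(x)=a\cdot x$. The constant term is the value of $G$ for the slope $a$. By \eqref{decay}, the linear term is the integral of $\nabla\psi-a$ against a kernel that is continuous in $a$ and bounded by a multiple of $w$. The remainder is $O(\mathcal E)$. Integration in $s$ and $z$ gives (i).

(ii) Choose $\phi,\phi'\in C_c^\infty(\overline\HH)$ within distance $\eps$ of the two solutions for $\psi_0$. The gradients $\nabla\psi$ are bounded and converge in $L^1_{\mathrm{loc}}$. So $Q_\psi(\phi,\cdot)$, $Q_\psi(\cdot,\phi')$ and $g_\psi$ converge in norm to the corresponding functionals for $\psi_0$. By \eqref{local} and \eqref{var}, the two values of $G$ differ by $O(\eps^2)$ in the limit. Let $\eps\to0$, and use dominated convergence in $s$ and $z$.
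\end{proof}

\subsection{Passing to the limit}
The next lemma is a standard consequence of slicing. For the integrand $|v(y+\delta x)-v(y)|^2$ compare \cite{Po}.

\begin{lemma}\label{L:BV}
Let $F(y,a,b)$ be continuous, with compact support in $y$. For $x\in\R^n$, as $\delta\to0$,
\begin{multline*}
\frac1\delta\int F(y,v(y),v(y+\delta x))\cdot(v(y+\delta x)-v(y))\dd y\\
\longrightarrow\int F(y,\tilde v,\tilde v)\cdot\mathrm d(\tilde Dv\,x)+\int_{J_v}F(y,v^-,v^+)\cdot(v^+-v^-)\,|x\cdot n_v|\dd\cH^{n-1},
\end{multline*}
where the traces are labelled so that $x$ points to the side of $v^+$. The left-hand side is $O(\|F\|_\infty|x|)$.
\end{lemma}

\begin{proof}
By slicing and dominated convergence we may assume $n=1$ and $x=1$. By Fubini's theorem the left-hand side is then the integral of
\[
\frac1\delta\int_{r-\delta}^rF(y,v(y),v(y+\delta))\dd y
\]
against $\mathrm dDv(r)$. This function is bounded by $\|F\|_\infty$, and it tends to $F(r,v(r-),v(r+))$ for every $r$.
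\end{proof}

Put $\ell(a)=\la a\ra\int k_a(x)\otimes x\dd x$ and
\[
P_\delta(y)=\chi(y)\,\la v(y)\ra\,\bigl(e_\delta(y)-e(v(y))\bigr).
\]
For $y\in J_v$ and $r\neq0$, let $P(y,r)$ be the corresponding quantity for the tangent wedge at $y$. That is, $P(y,r)=\chi(y)\la v^\pm\ra(e(\psi_r)-e(v^\pm))$ for $\pm r>0$, where $\nabla\psi_r$ is the step function at $y$, seen from a point at signed distance $r$ from its jump.

\begin{proposition}\label{P:limit}
As $\delta\to0$,
\[
\frac1\delta\int P_\delta\dd y\longrightarrow\int\chi\,\ell(\tilde v):\mathrm d\tilde Dv+\int_{J_v}\int_\R P(y,r)\dd r\dd\cH^{n-1}(y).
\]
\end{proposition}

\begin{proof}
Let
\begin{align*}
L_\delta(y)&=\chi(y)\la v(y)\ra\int k_{v(y)}(x)\cdot(v(y+\delta x)-v(y))\dd x,\\
\mathcal E_\delta(y)&=\chi(y)\int w(x)|v(y+\delta x)-v(y)|^2\dd x,
\end{align*}
and define $L(y,r)$ and $\mathcal E(y,r)$ from the step function in the same way. By Lemma~\ref{L:taylor}(i),
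\begin{equation}\label{dom}
|P_\delta-L_\delta|\lesssim\mathcal E_\delta+\delta^{n+1}\chi .
\end{equation}
We apply Lemma~\ref{L:BV} for fixed $x$ and then integrate in $x$, which is allowed because $\int|x|w<\infty$. For the step function, the distances $r$ from which the shift by $x$ crosses the jump form an interval of length $|x\cdot n_v|$. Hence
\begin{equation}\label{LE}
\frac1\delta\int L_\delta\to\int\chi\,\ell(\tilde v):\mathrm d\tilde Dv+\int_{J_v}\int_\R L,\qquad\frac1\delta\int\mathcal E_\delta\to\int_{J_v}\int_\R\mathcal E .
\end{equation}

Up to an $\cH^{n-1}$-null set, $J_v$ is a disjoint union of compact sets $K_i$, each contained in a $C^1$-graph in some direction $u_i$. For $i_0,T\ge1$ let
\[
Z_\delta=\bigcup_{i\le i_0}\{y+\delta r u_i:y\in K_i,\ |r|<T\}.
\]
The union is disjoint for small $\delta$. For any bounded function $F$,
\[
\frac1\delta\int_{Z_\delta}F=\sum_{i\le i_0}\int_{K_i}\int_{-T}^TF(y+\delta ru_i)\,|u_i\cdot n_v|\dd r\dd\cH^{n-1}(y).
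\]
For almost every $y\in K_i$ and $r\ne0$, the functions $v(y+\delta ru_i+\delta\,\cdot)$ converge in $L^1_{\mathrm{loc}}$ to the shifted step function. The values $v(y+\delta ru_i)$ converge to the corresponding trace. By Lemma~\ref{L:taylor}(ii) and dominated convergence, the normalized integrals of $P_\delta$, $L_\delta$ and $\mathcal E_\delta$ over $Z_\delta$ converge. Their limits are the integrals of $P$, $L$ and $\mathcal E$ over
\[
\{(y,r):y\in K_i,\ i\le i_0,\ |r|<T|u_i\cdot n_v|\}.
\]
Passing to the limit in \eqref{dom} also gives $|P-L|\lesssim\mathcal E$.

These sets exhaust $J_v\times\R$ as $i_0,T\to\infty$. By the second limit in \eqref{LE}, the upper limit of $\delta^{-1}\int_{\R^n\setminus Z_\delta}\mathcal E_\delta$ therefore tends to zero as $i_0,T\to\infty$. By \eqref{dom} the same is true for $|P_\delta-L_\delta|$. Thus $\delta^{-1}\int(P_\delta-L_\delta)\to\int_{J_v}\int_\R(P-L)$. Adding the first limit in \eqref{LE} completes the proof.
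\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:second}]
\textbf{Step 1}: existence of $W_1$. Use a continuous partition of unity on $\Gamma$ in \eqref{density}. Proposition~\ref{P:limit} gives numbers $A_0(f)$ and $A_1(f)$ with
\[
\tr f(\delta N_0)=A_0(f)\delta^{-n}+A_1(f)\delta^{1-n}+o(\delta^{1-n}).
\]
For $\lambda>0$ put $r_\delta(\lambda)=\delta^{n-1}\bigl(\cN(\lambda/\delta)-W_0(\lambda/\delta)^n\bigr)$. By Corollary~\ref{C:sharp},
\begin{equation}\label{rbound}
|r_\delta(\lambda)|\lesssim(\delta+\lambda)^{n-1}.
\end{equation}
We also have
\[
\tr f(\delta N_0)=-W_0\delta^{-n}\int_0^\infty f'(\lambda)\lambda^n\dd\lambda-\delta^{1-n}\int_0^\infty f'r_\delta .
\]
The last integral is bounded, so the leading terms of the two expansions agree, and $-\int f'r_\delta\to A_1(f)$.

Every function in $C_c^\infty(0,\kappa)$ is the restriction of such an $f'$. So $r_\delta$ converges weak$^*$ in $L^\infty(0,\kappa)$. The identity $r_{t\delta}(\lambda)=t^{n-1}r_\delta(\lambda/t)$ extends this convergence to all bounded intervals. It also shows that the limit is homogeneous of degree $n-1$. Hence the limit is $W_1\lambda^{n-1}$ for some $W_1$. In view of \eqref{rbound} we may test with $\gamma(1-\lambda)_+^{\gamma-1}$ and with $\mathrm e^{-\lambda}$. This gives \eqref{riesz} and \eqref{heat}. Moreover,
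\[
A_1(f)=W_1I(f),\qquad I(f)=-\int_0^\infty f'(\lambda)\lambda^{n-1}\dd\lambda .
\]

\textbf{Step 2}: the form of $A_1(f)$ for the Laplacian. Now the density $e$ is invariant under rigid motions. In particular, $e(a)=e(0)$ for all $a$. For a smooth domain, Lemma~\ref{L:taylor}(i) gives at each point
\[
\delta^{-1}(e_\delta(y)-e(0))\longrightarrow\la\nabla\varphi(y)\ra^{-1}\,\ell(\nabla\varphi(y)):D^2\varphi(y).
\]
The left-hand side does not depend on the chart. Charts over the tangent plane show that the limit is an orthogonally invariant linear function of the second fundamental form. So it is $c_f$ times the mean curvature, for a constant $c_f$. Since $\nabla\varphi(y)$ and $D^2\varphi(y)$ are arbitrary, we obtain
\[
\ell(a):M=c_f\Bigl(\tr M-\frac{Ma\cdot a}{1+|a|^2}\Bigr)\qquad\text{for all symmetric }M .
\]
The measure $\tilde Dv$ is symmetric. Thus the first term in Proposition~\ref{P:limit} is $c_f\int\chi\dd\mathsf H$.

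In the second term, $\la v^\pm\ra\dd r\dd\cH^{n-1}$ is the surface measure on the faces of the tangent wedge. So this term equals $\int_J\chi B_f(\vartheta)\dd\cH^{n-1}$. Here $B_f(\vartheta)$ is the integral of $e-e(0)$ over the two half-lines that bound a normal cross-section of the wedge of angle $\vartheta$. Altogether,
\begin{equation}\label{A1}
W_1I(f)=c_f\,\mathsf H(\Gamma\setminus J)+\int_JB_f(\vartheta)\dd\cH^{n-1}.
\end{equation}

\textbf{Step 3}: the constants. The angles that occur for $\Omega$ lie in a compact subset of $(0,2\pi)$. For each such $\vartheta$, consider the intersection or the union of two unit balls whose edge has the constant angle $\vartheta$. These domains have charts with uniformly bounded Lipschitz constants. So we can choose one $f$ with $I(f)=1$ that is admissible for all of them, for the unit ball and for $\Omega$.

On the unit ball, with $k=\lceil\lambda\rceil-1$,
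\[
\cN(\lambda)=\binom{k+n}{n}+\binom{k+n-1}{n}=\frac2{n!}\Bigl(k^n+\frac{n^2}2k^{n-1}\Bigr)+O(\lambda^{n-2}).
\]
The mean value of $\lambda-k$ is $\frac12$, so $W_1=\frac{n(n-1)}2W_0$. Since $\mathsf H=n\sigma$ on the sphere, \eqref{A1} gives
\[
c_f=\frac{(n-1)|\mathbb B^n|}{2(2\pi)^n}.
\]
Now apply \eqref{A1} to the domain made of two balls. It expresses $B_f(\vartheta)$ through the coefficient $W_1$, the measure $\mathsf H$ and the edge of that domain. So $b_n(\vartheta):=B_f(\vartheta)$ does not depend on $f$ or on $\Omega$, and \eqref{A1} is \eqref{W1}.
\end{proof}

\begin{remark}
Let $\Omega$ be convex and of class $C^1$, so that $J=\emptyset$. Approximate it by smooth convex domains. In the charts, the gradients converge locally uniformly and the Hessians converge weakly. Hence $\mathsf H(\Gamma)$ is the total mean curvature that appears in Steiner's formula. For $n=2$ it equals $4\pi$ times the mean width, and \eqref{W1} says that $W_1$ is half the mean width.
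\end{remark}

\end{document}
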